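# Black noise in three and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Black noises have been known only over the line and the plane. We show that they exist over $\mathbb R^d$ for every $d$. First, the critical two-dimensional stochastic heat flow is a black noise over three-dimensional space-time. Second, in every dimension we construct a continuum of pairwise non-isomorphic black noises, each invariant under all $C^2$ diffeomorphisms.

## 1. Introduction

All $\sigma$-fields are completed. We write $\mathcal G=\mathcal G_1\otimes\mathcal G_2$ if $\mathcal G_1$ and $\mathcal G_2$ are independent and generate $\mathcal G$. A *box* is a product of $d$ open intervals, bounded or not.

Following [T1, T2, EF], a *noise over $\mathbb R^d$* consists of a probability space $(\Omega,\mathcal F,\mathbb P)$ with separable $L^2$, sub-$\sigma$-fields $\mathcal F_R$ indexed by boxes, and a measurable measure-preserving action of $\mathbb R^d$, such that:

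- **(N1)** $\mathcal F_R=\mathcal F_{R_1}\otimes\mathcal F_{R_2}$ whenever a hyperplane cuts $R$ into boxes $R_1,R_2$;
- **(N2)** translation by $z$ carries $\mathcal F_R$ to $\mathcal F_{R+z}$;
- **(N3)** the $\mathcal F_R$ with $R$ bounded generate $\mathcal F$.

Write $P_R=\mathbb E[\,\cdot\mid\mathcal F_R]$. A variable $F\in L^2$ is *linear* if $P_RF=P_{R_1}F+P_{R_2}F$ for all cuts as in (N1). Gaussian and Poisson noises are generated by their linear variables. A noise is *black* if $\mathcal F$ is nontrivial and $0$ is the only linear variable.

### Previous results

Tsirelson and Vershik [TV] obtained the first black noise over $\mathbb R$, as a subsequential projective limit. Later examples over $\mathbb R$, indexed by time, include Arratia's coalescing flow [T1], sticky flows [LR], the directed landscape [HP] and the stochastic heat flow [GT]; see also [CD].

Three black noises over $\mathbb R^2$ are known:

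- critical percolation (Schramm and Smirnov [SS]);
- the Brownian web (Ellis and Feldheim [EF], who asked for further examples);
- the directed landscape (Ganguly, Ginsburg and Himwich [GGH], 2026).

In each case the main difficulty is (N1), which says that no information is lost along a cut. To our knowledge, no black noise over $\mathbb R^d$ with $d\ge3$ was known.

Berestycki, Garban and Sen [BGS] adapted the Schramm–Smirnov framework to coalescing flows in order to dispense with the non-crossing property of planar paths. They announced that the resulting flows are black noises. This raises the question of whether black noise in several dimensions needs the plane at all. Coalescing Brownian motions in $\mathbb R^2$ cannot answer it, because they never meet. We answer it first with the flow whose two-particle motion has a point interaction, and then by a construction valid in all dimensions.

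### A stochastic flow that is a black noise over $\mathbb R^3$

Let $\xi$ be white noise on $\mathbb R\times\mathbb R^2$. Let $\rho\in C_c^\infty(\mathbb R^2)$ be an even probability density. Put $\rho_\varepsilon=\varepsilon^{-2}\rho(\cdot/\varepsilon)$, $\xi^\varepsilon=\rho_\varepsilon*\xi$ (convolution in space) and $\Phi_\varepsilon=\rho_\varepsilon*\rho_\varepsilon$. Fix $\theta\in\mathbb R$ and the critical coupling
$$\beta_\varepsilon=\frac{2\pi}{|\log\varepsilon|}+\frac{\pi(\theta+c_\rho)}{|\log\varepsilon|^2},$$
with $c_\rho$ the constant of [Tsa, §1.2].

For a Borel set $A\subset\mathbb R^3$, let $Z^{\varepsilon,A}_{s,t}(x,y)$ be the fundamental solution of the Itô equation
$$\partial_tZ=\tfrac12\Delta Z+\sqrt{\beta_\varepsilon}\,\mathbf 1_A\,\xi^\varepsilon Z .$$
We regard it as a measure on $\mathbb R^4$ and write $Z^{\varepsilon,A}_{s,t}(f)$ for $f\in C_c(\mathbb R^4)$. The process $Z^\varepsilon=Z^{\varepsilon,\mathbb R^3}$ converges in law to the *critical stochastic heat flow* $Z$ [CSZ, Tsa]. Put $\mathcal F=\sigma(Z)$ and $\mathcal F_{s,t}=\sigma(Z_{u,v}:s\le u<v\le t)$.

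Call a closed set $H\subset\mathbb R^3$ *thin* if, for every $r$,
$$\operatorname{Leb}\{z:|z|\le r,\ \operatorname{dist}(z,H)\le\eta\}=o(|\log\eta|^{-2})\qquad(\eta\to0).$$
Call a Borel set *regular* if its boundary is thin. Regular sets form a Boolean algebra. It contains all boxes, and all Borel sets whose boundary has upper Minkowski dimension less than $3$.

**Theorem A.** *As $\varepsilon\to0$, the variables $Z^{\varepsilon,A}_{s,t}(f)$, for $A$ regular, converge jointly in finite-dimensional distributions to variables $Z^A_{s,t}(f)$ that are measurable functions of $Z=Z^{\mathbb R^3}$. The $\sigma$-fields $\mathcal F_A=\sigma(Z^A)$ satisfy*
$$\mathcal F_{A\cup A'}=\mathcal F_A\otimes\mathcal F_{A'}\quad\text{for disjoint regular }A,A',\qquad \mathcal F_{(s,t)\times\mathbb R^2}=\mathcal F_{s,t}.$$
*With these $\sigma$-fields, the critical stochastic heat flow is a black noise over $\mathbb R^3$.*

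The new content is the construction of the local $\sigma$-fields and their factorization. Blackness then follows from the temporal result of [GT].

### Diffeomorphism-invariant black noise in every dimension

Below, $C^{1,\alpha}$ means that the derivative is locally $\alpha$-Hölder. Two noises are *isomorphic* if some isomorphism of their probability spaces matches their $\sigma$-fields box by box.

**Theorem B.** *For every $d\ge1$ and $\gamma\in(0,1)$ there is a black noise over $\mathbb R^d$, with $\sigma$-fields $\mathcal F_U$ defined for all open sets $U$, that has the following properties.*

1. *Disjoint open sets have independent $\sigma$-fields, and $\mathcal F_{\bigcup U_i}=\bigvee\mathcal F_{U_i}$ for every family of open sets.*
2. *Let $K$ be closed. If its Hausdorff measure $\mathcal H^{d-\gamma}(K)$ is zero, then $\mathcal F_{U\setminus K}=\mathcal F_U$ for all open $U$. If $\dim_HK>d-\gamma$, then $\mathcal F_{\mathbb R^d\setminus K}\ne\mathcal F$.*
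3. *Let $\gamma/2<\alpha\le1$. Every $C^{1,\alpha}$ diffeomorphism $\varphi:U\to V$ between open sets induces an isomorphism of probability algebras $T_\varphi:\mathcal F_U\to\mathcal F_V$. These isomorphisms satisfy $T_{\psi\circ\varphi}=T_\psi T_\varphi$, are compatible with restriction to open subsets, and extend the action of translations.*
4. *The noises for different values of $\gamma$ are not isomorphic.*

In particular, conformally invariant black noises exist in every dimension. Parts 3 and 4 are new in the plane as well. Part 2 exhibits a continuum of levels of sensitivity indexed by dimension, of the kind envisaged in [T1, §6d]. Invariance under all homeomorphisms cannot be expected; see [T3].

The noises of Theorem B are built for the purpose, and we do not claim that they arise from familiar lattice models. The idea of a projective limit of local nonlinear maps comes from [TV]. Our maps send white noise exactly to white noise, so no subsequences are needed. Their sensitivity is governed by a branching random walk.

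Section 2 proves Theorem A. Sections 3–6 are independent of it and prove Theorem B.

## 2. Proof of Theorem A

### 2.1. Quoted results

Let $p_u(x)=(2\pi u)^{-1}e^{-|x|^2/2u}$. We use three known facts.

**(F1)** [Tsa, §1.2] $Z^\varepsilon$ converges in law to the nondeterministic process $Z$, as a continuous function of $s\le t$ with values in the measures on $\mathbb R^4$ under the vague topology.

**(F2)** [BC; GQT, Theorem 1.6, for two particles in the relative coordinate] For each $u>0$, the operator $Q^\varepsilon_u=\exp(u(\Delta+\beta_\varepsilon\Phi_\varepsilon))$ converges strongly on $L^2(\mathbb R^2)$ to the operator with kernel
$$Q_u(x,y)=p_{2u}(x-y)+\iint_{0<a<a'<u}p_{2a}(x)\,\mathsf j(a'-a)\,p_{2(u-a')}(y)\,da\,da'.$$
Here $\mathsf j(a)=4\pi\int_0^\infty a^{v-1}e^{\theta v}\Gamma(v)^{-1}dv$ is positive and integrable on bounded intervals.

**(F3)** [GT, Theorem 1.1] If $F\in L^2(\mathcal F)$ satisfies $\mathbb E[F|\mathcal F_{s,t}]=\mathbb E[F|\mathcal F_{s,u}]+\mathbb E[F|\mathcal F_{u,t}]$ for all $s<u<t$, then $F=0$.

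### 2.2. Switching the noise on and off along a path

Fix $s<t$ and $f\in C_c(\mathbb R^4)$ with $|f|\le1$. Let $\mathbf B$ be the $\sigma$-finite law of planar Brownian motion on $[s,t]$ started from Lebesgue measure.

A *switch* is a Borel function $\chi(u,\omega)\in\{0,1\}$ of a time and a path. Let $\mathcal E_\chi(\omega)$ be the exponential of the Gaussian variable $\sqrt{\beta_\varepsilon}\int_s^t\chi(u,\omega)\xi^\varepsilon(u,\omega_u)\,du$, normalized to have mean one. Put
$$Z^\varepsilon[\chi]=\int f(\omega_s,\omega_t)\,\mathcal E_\chi(\omega)\,\mathbf B(d\omega).$$
By the Feynman–Kac formula, the switch $\mathbf 1_A(u,\omega_u)$ gives $Z^{\varepsilon,A}_{s,t}(f)$.

For two paths, put $c=(\omega+\omega')/2$, $y=\omega-\omega'$ and $L(du)=\beta_\varepsilon\Phi_\varepsilon(y_u)\,du$. Then
$$\mathbb E[\mathcal E_\chi(\omega)\mathcal E_{\chi'}(\omega')]=\exp\int_s^t\chi(u,\omega)\chi'(u,\omega')\,L(du).\tag{2.1}$$
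Under $\mathbf B\otimes\mathbf B$, the law of $(c,y)$ is a product $\mathbf B^c\otimes\mathbf B^y$. Both factors are Brownian motions started from Lebesgue measure, and $y$ has generator $\Delta$.

Fix $r>0$ and let $h$ be the indicator of $\{|x|\le2r\}$. For an interval $I\subset[s,t]$ define
$$m_\varepsilon(I)=\int h(y_s)h(y_t)\,e^{L([s,t])}\big(1-e^{-L(I)}\big)\,\mathbf B^y(dy).$$

**Lemma 2.1.** *If $|I|\le1/2$, then $\lim_{\varepsilon\to0}m_\varepsilon(I)\le C|I|\log^2|I|$, with $C$ independent of $I$.*

*Proof.* Let $I$ have endpoints $u<u'$. Then
$$m_\varepsilon(I)=\big\langle Q^\varepsilon_{u-s}h,\ (Q^\varepsilon_{|I|}-e^{|I|\Delta})\,Q^\varepsilon_{t-u'}h\big\rangle.$$
By (F2), this converges to the same expression with $Q$ in place of $Q^\varepsilon$.

Put $\tau=t-s$ and $J=\int_0^\tau\mathsf j$. For $0\le v\le\tau$ we have $Q_vh\le1+J\int_0^\tau p_{2a'}\,da'$. Hence
$$\langle p_{2a},Q_vh\rangle\le1+J\int_0^\tau\frac{da'}{4\pi(a+a')}\le\lambda(a):=C\log(e+1/a).$$
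The limit is therefore at most
$$\iint_{0<a<a'<|I|}\lambda(a)\,\mathsf j(a'-a)\,\lambda(|I|-a')\,da\,da'\le J\int_0^{|I|}\lambda^2\le C|I|\log^2|I|,$$
where we used Cauchy–Schwarz at each fixed value of $a'-a$. ∎

For large $n$ put
$$\delta=(t-s)/n,\qquad\eta=\delta^{1/3},\qquad t_j=s+j\delta,\qquad I_j=[t_j,t_{j+1}).$$
The intervals $[t_{j+1}-\delta^2,t_{j+1})$ are the *gaps*. A path is *good* if its oscillation on each $I_j$ is at most $\eta$.

**Lemma 2.2.** *Let $H$ be thin. Suppose the switches $\chi_n,\chi_n'$ agree at $(u,\omega)$ whenever $\omega$ is good, $u<t$ lies in no gap, and $\operatorname{dist}((u,\omega_u),H)>2\eta$. Then*
$$\lim_{n\to\infty}\limsup_{\varepsilon\to0}\mathbb E\big|Z^\varepsilon[\chi_n]-Z^\varepsilon[\chi_n']\big|=0.$$

*Proof.* Let $\Gamma$ be the set of good paths that stay in $\{|x|\le r\}$. Paths outside $\Gamma$ contribute at most $2\int_{\Gamma^c}|f(\omega_s,\omega_t)|\,d\mathbf B$ in $L^1$. This bound does not depend on $\varepsilon$. It vanishes as $n\to\infty$ and then $r\to\infty$, because a Brownian path fails to be good with probability at most $Cn\exp(-\delta^{-1/3}/C)$. So it suffices, for fixed $r$, to bound the second moment of
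$$X=\int_\Gamma f(\omega_s,\omega_t)(\mathcal E_{\chi_n}-\mathcal E_{\chi'_n})(\omega)\,\mathbf B(d\omega).$$

Let $\mathcal T$ be the union of all gaps and of those $I_j$ for which $\operatorname{dist}((t_j,c_{t_j}),H)\le5\eta$. This set depends only on the centre of mass $c$.

Suppose $\omega,\omega'\in\Gamma$, $u\in I_j\setminus\mathcal T$ and $\Phi_\varepsilon(y_u)>0$. For small $\varepsilon$, both $(u,\omega_u)$ and $(u,\omega'_u)$ are within $3\eta$ of $(t_j,c_{t_j})$. They are therefore at distance more than $2\eta$ from $H$, and the two switches agree at time $u$ on both paths.

Expand $\mathbb E[(\mathcal E_{\chi_n}-\mathcal E_{\chi'_n})(\omega)\,(\mathcal E_{\chi_n}-\mathcal E_{\chi'_n})(\omega')]$ using (2.1). The four exponents receive the same contribution from $\mathcal T^c$, and it is at most $L(\mathcal T^c)$. Their contributions from $\mathcal T$ lie in $[0,L(\mathcal T)]$. So the expectation is bounded in absolute value by
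$$2e^{L(\mathcal T^c)}\big(e^{L(\mathcal T)}-1\big)\le2e^{L([s,t])}\sum_I\big(1-e^{-L(I)}\big),$$
where $I$ runs over the intervals making up $\mathcal T$.

On $\Gamma\times\Gamma$ we have $|c|\le r$ and $|y|\le2r$ at all times. Integrating over $c$ and $y$ separately gives
$$\mathbb EX^2\le2\pi r^2\sum_{\text{gaps }I}m_\varepsilon(I)+2\sum_j\operatorname{Leb}\{|x|\le r:\operatorname{dist}((t_j,x),H)\le5\eta\}\,m_\varepsilon(I_j).$$
By Lemma 2.1,
$$\limsup_{\varepsilon\to0}\mathbb EX^2\le C\log^2\delta\,\Big(\delta+\operatorname{Leb}\{(u,x):s\le u\le t,\ |x|\le r,\ \operatorname{dist}((u,x),H)\le6\eta\}\Big).$$
This tends to $0$ because $H$ is thin. ∎

### 2.3. Patching two flows

**Lemma 2.3.** *Let $D$ be regular, let $A_0,A_1$ be Borel, and put $A=(A_1\cap D)\cup(A_0\setminus D)$. There are polynomials $\Pi_k$, independent of $\varepsilon$, each in finitely many variables of the form $Z^{\varepsilon,A_i}_{u,v}(f')$ with $f'\in C_c(\mathbb R^4)$, such that*
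$$\lim_{k\to\infty}\limsup_{\varepsilon\to0}\mathbb E\big|Z^{\varepsilon,A}_{s,t}(f)-\Pi_k(Z^{\varepsilon,A_0},Z^{\varepsilon,A_1})\big|=0.$$

*Proof.* We let the path choose between the two flows at the start of each time step. Put $i_j=\mathbf 1_D(t_j,\omega_{t_j})$. Let $\chi_n'$ vanish on the gaps and equal $\mathbf 1_{A_{i_j}}(u,\omega_u)$ on the rest of $I_j$.

Suppose $\omega$ is good, $u\in I_j$, and $(u,\omega_u)$ is at distance more than $2\eta$ from $\partial D$. Then $\mathbf 1_D(u,\omega_u)=i_j$. So Lemma 2.2 applies with $H=\partial D$ and $\chi_n=\mathbf 1_A(u,\omega_u)$. It remains to approximate $Z^\varepsilon[\chi'_n]$ for fixed $n$.

By the Markov property,
$$Z^\varepsilon[\chi_n']=\sum_{\mathbf i\in\{0,1\}^n}\int\Psi_{\mathbf i}\ \prod_{j=0}^{n-1}Z^{\varepsilon,A_{i_j}}_{t_j,\,t_{j+1}-\delta^2}(dx_j,dy_j),$$
where
$$\Psi_{\mathbf i}=\int f(x_0,x_n)\prod_{j=0}^{n-1}\mathbf 1\{\mathbf 1_D(t_j,x_j)=i_j\}\,p_{\delta^2}(y_j-x_{j+1})\,dx_n .$$
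The product measures are positive. By independence in time, their mean is $\mu=\bigotimes_jp_{\delta-\delta^2}(x_j-y_j)\,dx_j\,dy_j$ for every $\varepsilon$.

We have $\Psi_{\mathbf i}\in L^1(\mu)$. Approximate it in $L^1(\mu)$ by finite sums of tensor products of functions in $C_c(\mathbb R^4)$. This approximates $Z^\varepsilon[\chi'_n]$ by polynomials in $L^1(\mathbb P)$, uniformly in $\varepsilon$. ∎

### 2.4. Conclusion of the proof

*Construction of $Z^A$.* For regular $A$, apply Lemma 2.3 with $D=A$, $A_1=\mathbb R^3$ and $A_0=\emptyset$. Since $Z^{\varepsilon,\emptyset}$ is deterministic, $\Pi_k$ is a polynomial in $Z^\varepsilon$ alone. By (F1) and Fatou's lemma,
$$\mathbb E|\Pi_k(Z)-\Pi_l(Z)|\le\liminf_{\varepsilon\to0}\mathbb E|\Pi_k(Z^\varepsilon)-\Pi_l(Z^\varepsilon)|\longrightarrow0\qquad(k,l\to\infty).$$
Define $Z^A_{s,t}(f)=\lim_k\Pi_k(Z)$. The approximation in Lemma 2.3 is uniform as $\varepsilon\to0$, so any finite collection of these variables is the joint limit in law of the corresponding $Z^{\varepsilon,A}_{s,t}(f)$.

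*Generation.* Joint convergence and Fatou's lemma let us pass to the limit in Lemma 2.3. For regular $D,A_0,A_1$ we get
$$\mathcal F_{(A_1\cap D)\cup(A_0\setminus D)}\subset\mathcal F_{A_0}\vee\mathcal F_{A_1}.$$
Taking $A_0=\emptyset$ and $D\subset A_1$ shows that $\mathcal F_A$ increases with $A$. Taking $D=A_1$ then gives $\mathcal F_{A_0\cup A_1}=\mathcal F_{A_0}\vee\mathcal F_{A_1}$.

*Independence.* Let $A^\eta=\{z\in A:\operatorname{dist}(z,\partial A)>\eta\}$. For small $\varepsilon$, $Z^{\varepsilon,A^\eta}$ depends only on the restriction of $\xi$ to $A$. By Lemma 2.2 with $H=\partial A$, every $Z^{\varepsilon,A}_{s,t}(f)$ is approximated in $L^1$ by such variables, uniformly as $\varepsilon\to0$. For disjoint $A,A'$ these approximations are independent. Hence so are $Z^A$ and $Z^{A'}$. This proves the product formula, and in particular (N1).

*Axioms (N2) and (N3).* Let $\tau_z$ denote space-time translation. The pairs $(\tau_zZ^\varepsilon,\tau_zZ^{\varepsilon,A})$ and $(Z^\varepsilon,Z^{\varepsilon,A+z})$ have the same law. In the limit, $\tau_z$ preserves the law of $Z$, and $Z^{A+z}\circ\tau_z=\tau_zZ^A$. This is (N2).

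For $A=(-r,r)^3$, the quantity $\mathbb E|Z_{s,t}(f)-Z^A_{s,t}(f)|$ is at most twice the $\mathbf B$-integral of $|f(\omega_s,\omega_t)|$ over paths whose graph leaves $A$. This tends to $0$ as $r\to\infty$, which gives (N3).

*Slabs and blackness.* Let $A=(s,t)\times\mathbb R^2$. For $s\le u<v\le t$ we have $Z^A_{u,v}=Z_{u,v}$, so $\mathcal F_{s,t}\subset\mathcal F_A$.

For general $u<v$, the variable $Z^{\varepsilon,A}_{u,v}(f)$ is either deterministic or equal to $Z^\varepsilon_{u\vee s,\,v\wedge t}(\tilde f)$, where $\tilde f$ is $f$ convolved with heat kernels. Approximating $\tilde f$ by $C_c$ functions in $L^1$ of the mean measure gives $\mathcal F_A\subset\mathcal F_{s,t}$.

Slabs are boxes. So a linear variable satisfies the hypothesis of (F3), and it vanishes. Theorem A is proved. ∎

## 3. The construction in dimension $d$

Fix $d\ge1$ and $\gamma\in(0,1)$, and put
$$b=4^\gamma-1,\qquad r_n=4^{-n},\qquad\ell_n=(n+2)^2.$$
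Thus $(1+b)^n=r_n^{-\gamma}$.

### 3.1. Cells and kernels

Let $G$ be the affine group of $\mathbb R^d$. An element $g=(x,M)$ acts by $g(z)=x+Mz$, and we call $x$ its *centre*. We use the left Haar measure $dg=|\det M|^{-d-1}dx\,dM$.

The *level-$n$ cell* of $g$ is the ellipsoid $C_n(g)=g(\{|z|\le r_n\})$. For open $U\subset\mathbb R^d$, define the open sets
$$G(U)=\{(x,M):x\in U\},\qquad G_n(U)=\{g:C_n(g)\subset U\}\subset G(U).$$

Fix smooth functions $\kappa_1\ge0$ on $\mathbb R^d$ and $\kappa_2\ge0$ on $d\times d$ matrices, each of $L^2$ norm one. Let them be supported in $\{|u|\le1/2\}$ and $\{\|S\|\le1\}$, where $\|\cdot\|$ is the operator norm. Let $u,S$ be independent with densities $\kappa_1^2,\kappa_2^2$, and put
$$h_n=(r_nu,\ I+S/\ell_n)\in G.$$
The Haar density of $h_n$ is $k_n^2$, where
$$k_n(r_nu,I+S/\ell_n)=\big(r_n^d\ell_n^{-d^2}\big)^{-1/2}\,|\det(I+S/\ell_n)|^{(d+1)/2}\,\kappa_1(u)\kappa_2(S).\tag{3.1}$$
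Write $k_n(g,g')=k_n(g^{-1}g')$. Then $k_n(g,\cdot)^2$ is the density of $gh_n$.

The *children* of a point $g$ at level $n$ are $g$ itself and the points of $\operatorname{supp}k_n(g,\cdot)$, all regarded at level $n+1$. Iterating defines *descendants*. Since $r_n/2+2r_{n+1}\le r_n$, every child $g'$ satisfies
$$C_{n+1}(g')\subset C_n(g).\tag{3.2}$$
Since $\prod_n(1+1/\ell_n)\le\prod_n(1-1/\ell_n)^{-1}=2$, every descendant $(x',M')$ of $(x,M)$ satisfies
$$\|(M^{-1}M')^{\pm1}\|\le2.\tag{3.3}$$
These two bounds give the following fact.

**(C)** Let $\Lambda_n\subset G_n(U)$ be compact, and let $\Lambda_N$ be the compact set of its level-$N$ descendants. The cells $C_N(g)$, for $g\in\Lambda_N$ and $N\ge n$, have diameter $O(r_N)$ and lie in a single compact subset of $U$. All the $\Lambda_N$ lie in a single compact subset of $G(U)$.

### 3.2. A tree of white noises

From now on a *white noise* is a centred, complex-linear Gaussian process $W$ on $L^2(G;\mathbb C)$ with
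$$\mathbb E\,W(f)\overline{W(f')}=\int f\overline{f'},\qquad\mathbb E\,W(f)W(f')=0.$$

Let $\mathcal G$ be independent of $W$, and let $\Theta$ be a real $\mathcal G$-measurable random field on $G$. Define $(e^{i\Theta}W)(f)=W(e^{i\Theta}f)$, conditionally on $\mathcal G$. Multiplication by $e^{i\Theta}$ is unitary, so *$e^{i\Theta}W$ is again a white noise independent of $\mathcal G$.*

Consider words $v=v_0\cdots v_{n-1}$ with $v_j\in\{0,\dots,\ell_j\}$, and call $|v|=n$ the level of $v$. Given independent white noises at level $n+1$, define for $|v|=n$
$$W_v=e^{i\Theta_v}W_{v0},\qquad\Theta_v(g)=\sqrt{b/\ell_n}\,\sum_{j=1}^{\ell_n}X_{vj}(g),\qquad X_{vj}(g)=\sqrt2\operatorname{Re}W_{vj}\big(k_n(g,\cdot)\big).\tag{3.4}$$
Each $X_{vj}(g)$ is standard normal, so $\Theta_v(g)$ is normal with variance $b$. The $W_v$ with $|v|=n$ are independent white noises. They are also independent of the family $(W_{vj})_{|v|=n,\,j\ge1}$.

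By Kolmogorov's extension theorem, there is a unique law for the whole family $(W_v)$ under which every level consists of independent white noises and (3.4) holds at every level. This is our probability space, with each $W_v$ realized as a random distribution on $G$. The recursion commutes with left multiplication, so $G$ acts measurably and preserves the law.

For Borel $D\subset G$ put
$$\mathcal A_n[D]=\sigma\big(W_v(f):|v|=n,\ f\in L^2(D)\big),\qquad\mathcal A_n=\mathcal A_n[G].$$
For open $U\subset\mathbb R^d$ put
$$\mathcal F^n_U=\mathcal A_n[G_n(U)],\qquad\mathcal F_U=\bigvee_n\mathcal F_U^n,\qquad\mathcal F=\mathcal F_{\mathbb R^d}=\bigvee_n\mathcal A_n.$$
By (3.2) and (3.4), $\mathcal F_U^n$ increases with $n$.

We call $W_v(f)$, with $|v|=n$ and $f\in C_c(G_n(U))$, a *generator* of $\mathcal F_U$. If $\Lambda_n=\operatorname{supp}f$, this generator is $\mathcal A_N[\Lambda_N]$-measurable for all $N\ge n$.

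**Proof of Theorem B(1).** If the $U_i$ are disjoint, then so are the $G_n(U_i)$. So the $\mathcal F^n_{U_i}$ are independent for each $n$, and therefore the $\mathcal F_{U_i}$ are independent.

Now let $U=\bigcup U_i$ be any union, and take a generator of $\mathcal F_U$. By (C) and the Lebesgue number lemma, for large $N$ the set $\Lambda_N$ is covered by finitely many of the $G_N(U_i)$. So the generator is $\bigvee\mathcal F_{U_i}$-measurable. The reverse inclusion is clear. ∎

This gives (N3), and left invariance gives (N2). Axiom (N1) is proved in Section 5.

## 4. There are no linear variables

Write $P_U=\mathbb E[\,\cdot\mid\mathcal F_U]$. Let $\mathcal K_N$ be the first Wiener chaos of level $N$, that is, the closed span of the $W_v(f)$ with $|v|=N$ and their conjugates. Let $\pi_N$ be the orthogonal projection onto $\mathcal K_N$.

**Lemma 4.1.** *If $F\in L^2(\mathcal A_n)$ and $N\ge n$, then $\|\pi_NF\|\le e^{-b(N-n)/2}\|F\|$.*

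*Proof.* Let $|v|=m$. The noises $W_{vj}$ with $j\ge1$ are independent of $\mathcal A_m$, and $W_{v0}=e^{-i\Theta_v}W_v$. Hence
$$\mathbb E[W_{vj}(f)\mid\mathcal A_m]=0\quad(j\ge1),\qquad\mathbb E[W_{v0}(f)\mid\mathcal A_m]=e^{-b/2}W_v(f).$$
So $\mathbb E[\,\cdot\mid\mathcal A_m]$ maps $\mathcal K_{m+1}$ into $\mathcal K_m$ with norm $e^{-b/2}$. Iterate and take adjoints. ∎

**Lemma 4.2.** *If $F\in L^2(\mathcal A_N)$ and $U$ is open, then $\|P_UF\|\le\|\mathbb E[F\mid\mathcal A_N[G(U)]]\|$.*

*Proof.* Fix $N'>N$. Call a level-$N'$ noise *principal* if its word is $v0\cdots0$ with $|v|=N$. Iterating (3.4) gives
$$W_v=e^{i\Psi_v}W_{v0\cdots0},\tag{4.1}$$
where $\Psi_v$ depends only on non-principal noises.

Let $\mathcal G$ be generated by the non-principal noises and by the restrictions of the principal ones to $G(U)$. It contains both $\mathcal F_U^{N'}$ and $\mathcal A_N[G(U)]$. Given $\mathcal G$, the restrictions to $G\setminus G(U)$ of the $W_v$ with $|v|=N$ are independent white noises. Therefore
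$$\mathbb E[F\mid\mathcal G]=\mathbb E[F\mid\mathcal A_N[G(U)]].$$
Project onto $L^2(\mathcal F^{N'}_U)$ and let $N'\to\infty$. ∎

Let $\mathcal D_l$ be the set of open dyadic cubes of side $2^{-l}$. Take $F\in L^2(\mathcal A_n)$ with mean zero, and expand it in the Wiener chaos of level $N\ge n$. The sum
$$\sum_{R\in\mathcal D_l}\big\|\mathbb E[F\mid\mathcal A_N[G(R)]]\big\|^2$$
is obtained by restricting each chaos kernel to the tuples whose centres lie in a common cube. Tuples of length at least two with equal centres form a null set. By dominated convergence, the sum tends to $\|\pi_NF\|^2$ as $l\to\infty$. Since $N$ is arbitrary, Lemmas 4.1 and 4.2 give
$$\lim_{l\to\infty}\sum_{R\in\mathcal D_l}\|P_RF\|^2=0.$$

Let $F'$ be linear. Then $\mathbb EF'=0$, and $F'=\sum_{R\in\mathcal D_l}P_RF'$ by (N3). The terms of this sum are orthogonal, so
$$|\langle F',F\rangle|\le\|F'\|\Big(\sum_{R\in\mathcal D_l}\|P_RF\|^2\Big)^{1/2}\longrightarrow0.$$
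Such $F$ are dense among mean-zero variables. Hence $F'=0$.

## 5. Factorization and removable sets

### 5.1. Propagation of a perturbation

Fix $N$ and a Borel set $D\subset G$. Take independent white noises $W_w$ with $|w|=N$. Obtain $W'_w$ by resampling $W_w$ independently on $D$.

For $|v|<N$, define $W_v$ by (3.4). Define $W'_v$ in the same way, using measurable kernels $k'_n\ge0$ with $\|k'_n(g,\cdot)\|_2=1$ in place of $k_n$. Put
$$b_n=\tfrac12\ell_n\big(1-e^{-2b/\ell_n}\big).$$
Then $0<b_n\le b$ and $b-b_n\le b^2/\ell_n$, which is summable.

**Lemma 5.1.** *There are measurable functions $q_n:G\to[0,1]$, for $n\le N$, with $q_N=\mathbf 1_D$ and*
$$\mathbb E\,W_v(f)\overline{W'_v(f')}=\int f\overline{f'}\,(1-q_n)\qquad(|v|=n).\tag{5.1}$$
*For $n<N$ they satisfy*
$$(1-q_{n+1})e^{-bs_n}\le1-q_n\le(1-q_{n+1})e^{-b_ns_n},\tag{5.2}$$
*where*
$$s_n(g)=\tfrac12\|k_n(g,\cdot)-k_n'(g,\cdot)\|_2^2+\int k_n(g,g')\,k'_n(g,g')\,q_{n+1}(g')\,dg'.$$
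*In particular, $q_n\le q_{n+1}+bs_n$.*

*Proof.* We use downward induction on $n$. The pairs $(W_w,W'_w)$ of any one level are independent and identically distributed. So, for $|v|=n$, the pair $(\Theta_v,\Theta'_v)$ is independent of $(W_{v0},W'_{v0})$. Conditioning on it gives (5.1) with
$$1-q_n(g)=(1-q_{n+1}(g))\,\big(\mathbb Ee^{ia(X-X')}\big)^{\ell_n},$$
where $a=\sqrt{b/\ell_n}$, $X=X_{v1}(g)$ and $X'=X'_{v1}(g)$.

As in (4.1), $(W_{v1},W'_{v1})=(e^{i\Psi}W_w,e^{i\Psi'}W'_w)$. Here $w=v10\cdots0$ has level $N$, and $(\Psi,\Psi')$ is independent of $(W_w,W'_w)$. Given $(\Psi,\Psi')$, the two noises $W_{v1},W'_{v1}$ are jointly Gaussian, and products $W_{v1}(f)W'_{v1}(f')$ have mean zero.

Thus $(X,X')$ is conditionally a Gaussian pair with standard marginals and a random correlation $\varrho\in[-1,1]$. By (5.1) at level $n+1$,
$$\mathbb E\varrho=\int k_n(g,\cdot)\,k'_n(g,\cdot)\,(1-q_{n+1})=1-s_n(g).$$
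Moreover $\mathbb Ee^{ia(X-X')}=\mathbb Ee^{-a^2(1-\varrho)}$. Convexity of $x\mapsto e^{-a^2x}$ on $[0,2]$ gives
$$e^{-a^2s_n}\le\mathbb Ee^{-a^2(1-\varrho)}\le1-\tfrac12s_n\big(1-e^{-2a^2}\big)\le e^{-b_ns_n/\ell_n}.$$
Raising to the power $\ell_n$ proves (5.2). ∎

### 5.2. Two branching random walks

Fix a word $v$ of level $n$ and $f\in L^2(G)$ of norm one. Start a particle at level $n$ with density $|f|^2$. A particle at $g$ at level $j$ has one child at $g$, and a Poisson number of further children at independent copies of $gh_j$. The Poisson mean is $b$ under $\mathbf P^+$ and $b_j$ under $\mathbf P^-$.

Let $\Sigma_N$ be the union of the cells of the level-$N$ particles. These compact sets decrease with $N$, by (3.2).

**Lemma 5.2.** *For closed $K\subset\mathbb R^d$ and $N\ge n$,*
$$\mathbf P^-(\Sigma_N\cap K\ne\emptyset)\le\big\|W_v(f)-\mathbb E[W_v(f)\mid\mathcal F^N_{K^c}]\big\|^2\le\mathbf P^+(\Sigma_N\cap K\ne\emptyset).$$

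*Proof.* Apply Lemma 5.1 with $k'=k$ and $D=\{g:C_N(g)\cap K\ne\emptyset\}$. Given $\mathcal A_N[G\setminus D]=\mathcal F^N_{K^c}$, the variables $W_v(f)$ and $W'_v(f)$ are independent and identically distributed. By (5.1), the middle term of the claim equals $\int|f|^2q_n$.

Let $q^+_j(g)$ be the $\mathbf P^+$-probability that a level-$j$ particle at $g$ has a level-$N$ descendant in $D$. Then $q_N^+=\mathbf 1_D$ and
$$1-q^+_j(g)=(1-q^+_{j+1}(g))\exp\Big(-b\int k_j(g,\cdot)^2q^+_{j+1}\Big).$$
The same holds for $q_j^-$, with $b_j$ in place of $b$. These recursions are monotone, so (5.2) gives $q^-_j\le q_j\le q^+_j$. ∎

### 5.3. Small sets are removable

Let $F=W_v(f)$ be a generator of $\mathcal F_U$, with $\|f\|_2=1$. Each descendant of the initial particle $g=(x,M)$ has the form $gh$, with $h$ independent of $g$. For fixed $M$ and $h$, its centre is $x$ plus a constant.

Since $f$ is bounded with compact support, we can integrate over $x$ and use (C). The expected number of level-$N$ cells that meet a given ball of radius $r_N$ is then at most
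$$C(1+b)^Nr_N^d=Cr_N^{d-\gamma}.$$
Hence $\Sigma=\bigcap_N\Sigma_N$ meets any ball of small radius $r$ with $\mathbf P^+$-probability at most $Cr^{d-\gamma}$.

Suppose $\mathcal H^{d-\gamma}(K)=0$. Covering $K$ by balls shows that $\Sigma\cap K=\emptyset$ almost surely. By compactness, $\mathbf P^+(\Sigma_N\cap K\ne\emptyset)\to0$. Lemma 5.2 now gives $\mathbb E[F\mid\mathcal F^N_{K^c}]\to F$.

Because $F$ is $\mathcal F^N_U$-measurable, this conditional expectation is measurable for
$$\mathcal A_N[G_N(U)\cap G_N(K^c)]=\mathcal F^N_{U\setminus K}.$$
Thus $\mathcal F_{U\setminus K}=\mathcal F_U$.

Hyperplanes have zero $\mathcal H^{d-\gamma}$-measure, since $\gamma<1$. Together with Theorem B(1), this proves (N1). By Section 4, **we have constructed a black noise over $\mathbb R^d$.**

### 5.4. Large sets are not removable

We use the standard second moment method. Suppose $\dim_HK>d-\gamma$. We may take $K$ compact. By Frostman's lemma, $K$ carries a probability measure $\nu$ with
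$$\iint|z-z'|^{\gamma-d}\,\nu(dz)\,\nu(dz')<\infty.$$

Take $v$ to be the empty word. Choose $f$ so that the initial particle $(x,M)$ has independent components, $\|M^{\pm1}\|\le2$, and $x$ is uniform on a ball containing the $10$-neighbourhood of $K$.

By (3.2), all centres stay within distance $2$ of $x$. By (3.3), each level-$j$ cell lies between the balls of radii $r_j/4$ and $4r_j$ about its centre. Write $x_p$ for the centre of a level-$N$ particle $p$, and set
$$Y=\sum_p\nu\big(B(x_p,r_N/4)\big).$$
If $Y>0$, then $\Sigma_N$ meets $K$. Since $\sum(b-b_j)<\infty$,
$$\mathbf E^-Y=c\,r_N^d\prod_{j<N}(1+b_j)\ge c'r_N^{d-\gamma}.$$

Consider ordered pairs $(p,p')$ whose last common ancestor has level $j\le N$, where $j=N$ means $p=p'$. Their expected number is at most $C(1+b)^{2N-j}=Cr_N^{-2\gamma}r_j^\gamma$. Given the family tree, each such pair satisfies
$$\mathbf P^-\big(|x_p-z|\le r_N/4,\ |x_{p'}-z'|\le r_N/4\big)\le C\,r_N^d\,(r_N/r_j)^d\,\mathbf 1\{|z-z'|\le9r_j\}.$$
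The three factors arise as follows.

- Both centres lie in the ancestor's cell. This gives the indicator.
- If $j<N$, one of the two lines leaves the ancestor $(x'',M'')$ by a random step $h_j$. Its translation part enters $x_p-x_{p'}$ as $\pm r_jM''u$, with $u$ independent of everything else. So $x_p-x_{p'}$ has density at most $Cr_j^{-d}$, which gives $(r_N/r_j)^d$.
- The initial centre $x$ has bounded density and is independent of $(x_p-x,\,x_{p'}-x)$. This gives $r_N^d$.

Summing over $j$,
$$\mathbf E^-Y^2\le Cr_N^{2(d-\gamma)}\iint\sum_{j\le N}r_j^{\gamma-d}\,\mathbf 1\{|z-z'|\le9r_j\}\,\nu(dz)\,\nu(dz')\le C'r_N^{2(d-\gamma)}.$$
So $\mathbf P^-(Y>0)\ge(\mathbf E^-Y)^2/\mathbf E^-Y^2$ is bounded below, uniformly in $N$. By Lemma 5.2 and martingale convergence, $W_v(f)$ is not $\mathcal F_{K^c}$-measurable. This completes the proof of Theorem B(2). ∎

**Proof of Theorem B(4).** By part 1, an isomorphism that matches the $\sigma$-fields of boxes also matches those of all open sets. Given $\gamma<\gamma'$, choose a compact $K$ with $d-\gamma'<\dim_HK<d-\gamma$. By part 2, the identity $\mathcal F_{K^c}=\mathcal F$ holds for $\gamma$ and fails for $\gamma'$. ∎

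## 6. Diffeomorphism invariance

Let $\varphi:U\to V$ be a $C^{1,\alpha}$ diffeomorphism. Its inverse is also $C^{1,\alpha}$. Define
$$\hat\varphi:G(U)\to G(V),\qquad\hat\varphi(x,M)=\big(\varphi(x),D\varphi(x)M\big).$$
This lift respects composition, and for affine $\varphi$ it is left multiplication. It also preserves Haar measure. Indeed, the changes of variable in $x$ and in $M$ contribute $|\det D\varphi|$ and $|\det D\varphi|^d$, and these cancel the change in the density $|\det M|^{-d-1}$.

So $\varphi$ acts exactly on the white noises of any single level. The recursion (3.4) is not invariant under this action. However, the mean-square error at level $N$ is about $r_N^{2\alpha}$, and the recursion amplifies it by at most $r_N^{-\gamma}$. We now make this precise.

**Lemma 6.1.** *Let $\Lambda\subset G(U)$ be compact. For large $N$ and all $g\in\Lambda$, the kernels $k_N(g,\cdot)$ and $k_N(\hat\varphi g,\cdot)$ are supported in $G(U)$ and $G(V)$ respectively, and*
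$$\|k_N(g,\cdot)-k_N(\hat\varphi g,\hat\varphi\,\cdot)\|_{L^2(G(U))}\le C\ell_Nr_N^\alpha.$$

*Proof.* The statement about supports follows from compactness.

Put $\psi=(\hat\varphi g)^{-1}\circ\varphi\circ g$. Then $k_N(\hat\varphi g,\hat\varphi(gh))=k_N(\hat\psi h)$, so we must bound $\|k_N-k_N\circ\hat\psi\|_2$. We have $\psi(0)=0$ and $D\psi(0)=I$. Hence, on a fixed small ball and uniformly in $g\in\Lambda$,
$$\|D\psi^{\pm1}(z)-I\|\le C|z|^\alpha,\qquad|\psi^{\pm1}(z)-z|\le C|z|^{1+\alpha}.$$

Use the coordinates $(u,S)$ defined by $h=(r_Nu,I+S/\ell_N)$, and let $E=\{|u|\le1,\ \|S\|\le2\}$. In these coordinates, $\hat\psi^{\pm1}$ moves each point of $E$ by at most $C\ell_Nr_N^\alpha$. So for large $N$, both $k_N$ and $k_N\circ\hat\psi$ are supported in $E$.

By (3.1), $k_N$ is Lipschitz in $(u,S)$ with constant $C(r_N^d\ell_N^{-d^2})^{-1/2}$. The Haar measure of $E$ is at most $Cr_N^d\ell_N^{-d^2}$. The bound follows. ∎

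Define the white noise $\varphi^*W$ on $G(U)$ by $(\varphi^*W)(f)=W(f\circ\hat\varphi^{-1})$. Substituting $\varphi^*W_w$ for $W_w$, for all $|w|=N$, gives an isomorphism of probability algebras
$$T^N_\varphi:\mathcal A_N[G(U)]\to\mathcal A_N[G(V)].$$
We use the same symbol for the induced unitary map on $L^2$. Clearly $T^N_{\psi\circ\varphi}=T^N_\psi T^N_\varphi$.

**Lemma 6.2.** *If $\alpha>\gamma/2$ and $F=W_v(f)$ is a generator of $\mathcal F_U$, then $T^N_\varphi F$ converges in $L^2$ to an $\mathcal F_V$-measurable limit.*

*Proof.* Let $n=|v|$. By (C), choose a compact $\Lambda\subset G(U)$ containing $\operatorname{supp}f$ and all its descendants. Take $N$ large.

As input at level $N+1$, use the noises $\varphi^*W_w$, extended to $G$ by independent white noise. Running (3.4) with the original kernels and testing the noise at $v$ against $f$ gives $T_\varphi^{N+1}F$.

Now run the recursion on the same input with a single change. For $g\in\Lambda$, use
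$$k_N'(g,g')=k_N(\hat\varphi g,\hat\varphi g')\quad\text{for }g'\in G(U),$$
extended by zero. This kernel has $L^2$ norm one. For $|w|=N$, the resulting phase on $\Lambda$ is $\Theta_w\circ\hat\varphi$. So the resulting level-$N$ noise agrees on $\Lambda$ with
$$e^{i\Theta_w\circ\hat\varphi}\,\varphi^*W_{w0}=\varphi^*W_w.$$
The output at $v$ is therefore $T^N_\varphi F$.

Apply Lemma 5.1 with top level $N+1$ and $D=\emptyset$. Then $q_{N+1}=0$, and $q_N\le C\ell_N^2r_N^{2\alpha}$ by Lemma 6.1. For $j<N$ we have $\sup q_j\le(1+b)\sup q_{j+1}$. By (5.1),
$$\|T^{N+1}_\varphi F-T^N_\varphi F\|^2=2\int|f|^2q_n\le C\ell_N^2\,r_N^{2\alpha-\gamma}.$$
The square roots of these bounds are summable, so $T^N_\varphi F$ converges.

Finally, $T^N_\varphi F$ is $\mathcal A_N[\hat\varphi\Lambda]$-measurable. The compact set $\hat\varphi\Lambda$ lies in $G_N(V)$ for large $N$. So $T^N_\varphi F$ is then $\mathcal F_V^N$-measurable, and the limit is $\mathcal F_V$-measurable. ∎

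**Proof of Theorem B(3).** For generators, put $T_\varphi F=\lim_NT^N_\varphi F$. Each $T^N_\varphi$ preserves joint laws, so $T_\varphi$ does too. It therefore extends to an embedding of probability algebras $\mathcal F_U\to\mathcal F_V$. By density, $T^N_\varphi F\to T_\varphi F$ for every $F\in\bigcup_nL^2(\mathcal F^n_U)$.

Compatibility with restriction is immediate from the definition. For affine $\varphi$ we have $k'=k$ in the last proof, so $T_\varphi$ is the action of Section 3.2.

Let $\psi$ be a second $C^{1,\alpha}$ diffeomorphism, defined on $V$, and let $F$ be a generator of $\mathcal F_U$. For large $m$ we have $T^m_\varphi F\in L^2(\mathcal F^m_V)$. For $N\ge m$,
$$\|T^N_{\psi\circ\varphi}F-T^N_\psi T^m_\varphi F\|=\|T^N_\varphi F-T^m_\varphi F\|.$$
Letting $N\to\infty$ and then $m\to\infty$ gives $T_{\psi\circ\varphi}=T_\psi T_\varphi$. In particular $T_{\varphi^{-1}}$ inverts $T_\varphi$, so $T_\varphi$ is an isomorphism. This completes the proof of Theorem B. ∎
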